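\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\def\P{\mathbb P}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\la{\lambda}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Kodaira fibrations of genus three]
{A sharp Hurwitz bound for Kodaira fibrations of genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the least degree of the Hodge class on a complete curve in
the moduli space $M_3$ of smooth curves is $1/42$. It follows that a
Kodaira fibration of genus three and signature $\sigma$ has at most
$21\sigma/2$ automorphisms, and this bound is sharp. The minimum is
attained by an explicit family of plane quartics over $\P^1$ with three
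singular members. From this family we obtain Kodaira fibrations of genus
three whose signature is any given positive multiple of four.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Preliminaries}

In \cite{Ko} and \cite{At}, Kodaira and Atiyah constructed smooth
non-isotrivial families of curves $f:S\to B$ over a smooth projective
curve, now called \emph{Kodaira fibrations}. The fibres have genus at
least three, and the signature of the surface is
\[
\sigma(S)=4\deg f_*\omega_{S/B}>0 .
\]

In this article we determine how small a complete family of genus three
can be. There are two ways to measure this. The first is the signature.
Lee, L\"onne and Rollenske \cite{LLR} asked whether any Kodaira fibration
has signature below $16$. The second is insensitive to base change. A
non-constant morphism from a smooth projective curve $\Gamma$ to the
coarse moduli space $M_3$ comes from a Kodaira fibration over some finite
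cover $B\to\Gamma$, and its \emph{Hodge degree}
\[
\la(\Gamma):=\frac{\deg f_*\omega_{S/B}}{\deg(B\to\Gamma)}\in\Q_{>0}
\]
does not depend on the cover. This is one of the modular invariants of a
fibration, whose lower bounds are studied in \cite{LT} and \cite{Sh}.

We write $\Aut(f)$ for the finite group of automorphisms of $S$ that
carry fibres to fibres. The first result concerns the Hodge degree.

\begin{thm}\label{T:main1}
\begin{enumerate}
\item Every non-constant morphism $\Gamma\to M_3$ from a smooth
projective curve has $\la(\Gamma)\ge 1/42$.
\item Equality holds for the morphism $\P^1\to M_3$ defined by the plane
quartics
\begin{equation}\label{E:family}
\begin{split}
F_s=z^4&-6s\,z^2(11x^2-16xy+7y^2)\\
&+s^2(28x^3z-3x^4-4x^3y-6x^2y^2-7y^4).
\end{split}
\end{equation}
\item Every Kodaira fibration $f:S\to B$ of fibre genus three satisfies
\[
|\Aut(f)|\le \tfrac{21}{2}\,\sigma(S).
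\]
Equality holds for fibrations of arbitrarily large signature.
\end{enumerate}
\end{thm}

\noindent Part (2) includes the assertion that all stable limits of the
family are smooth.

\medskip

The second result determines the signatures that occur in genus three.

\begin{thm}\label{T:main2}
Let $n\ge1$ and $b$ be integers with $2b-2\ge 11n$. There is a Kodaira
fibration of fibre genus three, base genus $b$ and signature $4n$.
\end{thm}

In particular, the least possible fibre genus and the least possible
signature occur together, over a hyperelliptic curve of genus seven. That
surface has $c_1^2=108$ and $c_2=48$.

The proofs compare the degree of an invariant with the orders of
vanishing that symmetry forces on it. In \S\ref{S:family} we find a
one-parameter subgroup of $GL(3)$ that replaces each singular member of
\eqref{E:family} by a smooth curve. The weights of these subgroups account
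for all zeros of the discriminant. In \S\ref{S:bound} we use Siegel
modular forms to show that a Hodge degree below $1/42$ could only be
$1/63$. We exclude that value by using the differentials of the forms of
weights four and six. Earlier work is discussed in \S\ref{S:other}.

The ground field is $\C$. We denote the Hodge bundle on the stack
$\mathcal M_3$ by $\E$ and its determinant by $\la$.

\section{An extremal family of plane quartics}\label{S:family}

\subsection{The discriminant and the Hodge bundle}\label{S:facts}
We recall some standard facts; see \cite{CFG}, \cite{LLLR} and \cite{CP}.
A smooth ternary quartic $F$ determines a basis
$\eta_x,\eta_y,\eta_z$ of holomorphic forms on its zero locus. Here
$\eta_\ell$ is the residue of $\ell\,\Omega/F$, where
$\Omega=x\,dy\,dz+y\,dz\,dx+z\,dx\,dy$. Put
$\zeta(F)=\eta_x\wedge\eta_y\wedge\eta_z$. If $F\circ A=c\,\tilde F$ with
$A\in GL(3)$, then
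\begin{equation}\label{E:transf}
\Disc F=\frac{c^{27}}{(\det A)^{36}}\Disc\tilde F,\qquad
\zeta(F)=\frac{(\det A)^4}{c^{3}}\,\zeta(\tilde F).
\end{equation}

Consider a smooth family over a disc whose central fibre is hyperelliptic
and whose general fibre is not. It has equations
\begin{equation}\label{E:hyp}
\tau W=Q,\qquad W^2=-K
\end{equation}
in $\P(1,1,1,2)$. Here $\tau$ is a function vanishing at the origin, and
$Q$ and $K$ are families of conics and quartics. At the origin $Q$ is
smooth and meets $K$ in eight distinct points. Conversely, such data
define a smooth family of genus three near the origin. The general fibre
is the quartic $F=Q^2+\tau^2K$, and
\begin{equation}\label{E:hyporders}
\Disc F=\tau^{28}\cdot(\text{unit}),\qquad
\tau\eta_x,\ \tau\eta_y,\ \tau\eta_z\ \text{ form a basis of }\E .
\end{equation}

It follows that $\chi:=\Disc(F)\,\zeta(F)^9$ is a section of $\la^9$ on
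$\mathcal M_3$. It vanishes exactly on the hyperelliptic locus, and is a
unit times $\tau$ in \eqref{E:hyp}. Likewise
\[
\Phi:=F(\eta_x,\eta_y,\eta_z)\otimes\zeta(F)^{-1}\chi
\]
is a nowhere vanishing section of $S^4\E\otimes\la^8$. In \eqref{E:hyp}
it is a unit times $Q^2+\tau^2K$.

\subsection{The three special fibres}
We measure orders of vanishing in the local parameters $s$, $1-s$ and
$1/s$ on $\P^1$.

\begin{prop}\label{P:family}
We have $\Disc F_s=c\,s^{36}(1-s)^6$ with $c\ne0$. After base changes of
orders $2$, $14$ and $6$ at $s=0$, $1$ and $\infty$ respectively, the
family \eqref{E:family} acquires smooth fibres there. As a section of
$\la$, the form $\zeta(F_s)$ has orders $-4$, $-9/14$ and $14/3$ at these
points.
\end{prop}

\begin{proof}
\emph{The fibre at $\infty$.} Put $s=u^{-6}$ and
$(x,y,z)=(uX,Y,u^{-3}Z)$. Then $F_s=u^{-12}\tilde F$, where $\tilde F$ is
polynomial in $u$ and
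\[
\tilde F|_{u=0}=28X^3Z+Z^4-42Y^2Z^2-7Y^4 .
\]
This quartic is smooth. Indeed, a singular point has $X^2Z=0$. The only
point of the curve with $Z=0$ is $[1,0,0]$, which is smooth, and the
binary form $Z^4-42Y^2Z^2-7Y^4$ has distinct roots. By \eqref{E:transf},
\[
\Disc F_s=u^{-252}\Disc\tilde F,\qquad \zeta(F_s)=u^{28}\zeta(\tilde F).
\]
Hence $\Disc F_s$ is a polynomial of degree exactly $42$ in $s$, and
$\zeta(F_s)$ has order $14/3$ at $\infty$.

\smallskip
\emph{The fibre at $1$.} Let $m=2y-x$ and $v=z-y$. Expanding both sides
gives the identity
\[
-27F_1=(9m^2+15mv+v^2-27xv)^2-28v^3(3m+v).
\]
In the original coordinates the conic on the right is
$z^2+14(2y-3x)z+9x^2+6xy+7y^2$. We also have $F_s=F_1+(1-s)H_s$, where
\[
\begin{split}
H_s={}&6z^2(11x^2-16xy+7y^2)\\
&-(1+s)(28x^3z-3x^4-4x^3y-6x^2y^2-7y^4).
\end{split}
\]
In the coordinates $x,m,v$, the coefficient of $x^4$ in $H_1$ is
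$H_1(1,\frac12,\frac12)=-7$.

Put $1-s=u^{14}$ and $(x,m,v)=(u^{-2}X,Y,u^2Z)$. This substitution has
constant determinant, and $-27F_s=Q^2+u^6K$ with $Q$ and $K$ polynomial
in $u$ and
\[
Q|_{u=0}=9(Y^2-3XZ),\qquad K|_{u=0}=189X^4-84YZ^3 .
\]
Parametrize the conic by $[1,3w,3w^2]$. The quartic restricts to
$189(1-36w^7)$, so it meets the conic in eight distinct points, one of
them being $w=\infty$. We are therefore in the situation \eqref{E:hyp}
with $\tau=u^3$. By \eqref{E:hyporders}, $\Disc F_s$ has order $84/14=6$
and $\zeta(F_s)$ has order $-9/14$.

\smallskip
\emph{The fibre at $0$.} Put $s=u^2$ and $(x,y,z)=(X,Y,uZ)$. Then
$F_s=u^4\tilde F$ with $\tilde F$ polynomial in $u$, and
\[
\Disc F_s=s^{36}\Disc\tilde F,\qquad \zeta(F_s)=s^{-4}\zeta(\tilde F).
\]
Thus $\Disc F_s$ is divisible by $s^{36}(1-s)^6$. Its degree is $42$, so
the quotient is a non-zero constant. In particular $\Disc\tilde F$ does
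not vanish at $u=0$, and this limit is smooth too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main1}, part (2)]
By Proposition~\ref{P:family} the moduli map sends all of $\P^1$ into
$M_3$. The section $\zeta(F_s)$ generates $\la$ away from $0,1,\infty$.
Hence
\[
\la(\P^1)=-4-\frac9{14}+\frac{14}3=\frac1{42}.\qedhere
\]
\end{proof}

\subsection{The base curves}
Let $B\to\P^1$ be a connected cover of degree $d$ whose ramification
indices over $0$, $1$ and $\infty$ are divisible by $2$, $14$ and $6$
respectively. By Proposition~\ref{P:family}, the pull-back of
\eqref{E:family} extends to a Kodaira fibration $S\to B$ with
\begin{equation}\label{E:sign}
\sigma(S)=4d/42 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:main2}]
The group $PSL(2,7)$ is generated by elements of orders $2$, $7$ and $3$
whose product is the identity. Its action on the $21$ cosets of a Sylow
$2$-subgroup defines a connected cover $Y\to\P^1$ branched over
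$0,1,\infty$. Elements of orders $7$ and $3$ fix no coset. An involution
fixes five cosets, because the $21$ involutions are conjugate and the
Sylow subgroup contains five of them. Hence
\[
2g(Y)-2=-42+8+18+14=-2 .
\]
Mark the five unramified points of $Y$ over $0$, the three points over
$1$ and the seven points over $\infty$.

Set $r=2b-2-11n$, so that $r\ge0$ and $r\equiv n\pmod 2$. We construct a
connected cover $B\to Y$ of degree $2n$ with $r$ simple branch points in
general position, and whose monodromy at each of the $15$ marked points
is an involution without fixed points.

Divide $2n$ letters into blocks of four, with one block of two if $n$ is
odd. Choose three involutions that act on each block of four as the three
non-trivial elements of the Klein four-group, and that all exchange the
letters of the block of two. Their product is trivial if $n$ is even. If
$n$ is odd it is a transposition, which we cancel with one simple branch
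point. Next choose involutions $a,a'$ without fixed points that generate
a transitive group, for instance the two perfect matchings of a
$2n$-cycle. Use the pair $a,a$ once and the pair $a',a'$ five times. For
the remaining simple branch points use pairs of equal transpositions.

These permutations act transitively and have trivial product, so they
define the required cover. We have $2g(B)-2=-4n+15n+r=2b-2$. The
composite $B\to\P^1$ has degree $42n$ and ramification indices $2,14,6$
over $0,1,\infty$. The theorem follows from \eqref{E:sign}.
\end{proof}

\section{The lower bound}\label{S:bound}

Throughout this section $\Gamma\to M_3$ is a non-constant morphism from a
smooth projective curve.

\subsection{Local exponents}

\begin{lemma}\label{L:generic}
The curve parametrized by a general point of $\Gamma$ has no non-trivial
automorphism.
\end{lemma}

\begin{proof}
Otherwise, after a finite base change, we have a Kodaira fibration with a
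fibrewise automorphism of prime order whose branch points form disjoint
sections of the quotient family. The quotient has genus zero or one, or
it has genus two and there are no branch points. The spaces $M_{0,n}$,
$M_{1,n}$ and $M_2$ are affine, so the pointed quotient has constant
moduli. A pointed curve has finitely many covers of a given degree
branched only at the marked points. So the family is isotrivial, a
contradiction.
\end{proof}

Hence there is a family of curves over a dense open subset of $\Gamma$.
Let $t$ be a local parameter at a point $P\in\Gamma$. After a minimal base
change $t=u^n$ the family has a smooth central fibre $C_P$, on which the
Galois group $\mu_n$ acts faithfully.

Choose a local basis $\omega_1,\omega_2,\omega_3$ of $\E$ consisting of
eigenvectors. The invariant sections are then the sums
$\sum u^{a_i}h_i(t)\,\omega_i$, for certain integers $0\le a_i<n$. We call
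$a_i$ the \emph{exponent} of $\omega_i$. Exponents add modulo $n$ in
tensor products. In an invariant holomorphic tensor, the coefficient of a
monomial of exponent $a$, where $0\le a<n$, is $u^a$ times a power series
in $t$.

Put $e_P=(a_1+a_2+a_3)/n\in\Q/\Z$, and measure orders in $t$ unless we
say otherwise. We shall use the following observation repeatedly.

\begin{quote}
$(*)$ A non-zero section of $\la^k$ over $\Gamma$ has order congruent to
$ke_P$ modulo $\Z$ at each point $P$. These orders are non-negative and
their sum is $k\la(\Gamma)$.
\end{quote}

\begin{lemma}\label{L:hypexp}
If $C_P$ is hyperelliptic, then $4e_P=0$ or $14e_P=0$. If the order of
$e_P$ is divisible by seven, then $C_P$ is the curve $y^2=x^7+1$.
\end{lemma}

\begin{proof}
Write $C_P$ as $y^2=h(x)$, with a generator of $\mu_n$ acting by
$(x,y)\mapsto(\xi x,\epsilon y)$. It acts on $\la$ by $(\xi^2/\epsilon)^3$.
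Since the eight branch points are distinct, $h$ contains monomials $x^i$
and $x^j$ with $i\in\{0,1\}$ and $j\in\{7,8\}$. Then
$\epsilon^2=\xi^i=\xi^j$. If $i+j=8$, we get $(\xi^2/\epsilon)^4=1$.
Otherwise $\xi^7=1$ and $(\xi^2/\epsilon)^{14}=1$. If in addition
$\xi\ne1$, then $h$ has only these two monomials, and $C_P$ is the stated
curve.
\end{proof}

\subsection{Siegel modular forms of low weight}
Lercier and Ritzenthaler \cite{LR}, building on \cite{Ts}, proved the
following about the ring of Siegel modular forms of degree three.
\begin{enumerate}
\item[(a)] Its minimal generators of weight at most $14$ have weights
$4,6,10,12,12,14$.
\item[(b)] It has a homogeneous system of parameters of weights
$4,12,12,14,18,20,30$. In particular these seven forms have no common
zero.
\end{enumerate}
Let $\alpha_4$ and $\alpha_6$ be the forms of weights $4$ and $6$ with
constant term one, and let $\beta$ be the parameter of weight $14$.

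If $g$ has weight $k$, its differential $dg$ is a section of
$S^2\E\otimes\la^k$ along $\{g=0\}$. We regard it as the symmetric matrix
with entries $\frac12(1+\delta_{ij})\,\partial g/\partial\tau_{ij}$. We
need the following result of Grushevsky, Ibukiyama, Mondello and Salvati
Manni \cite{GIMS}.
\begin{enumerate}
\item[(c)] There is a modular form of weight $3k+2$ whose restriction to
$\{g=0\}$ is $\det(dg)$.
\end{enumerate}

\begin{lemma}\label{L:four}
On $\{\alpha_4=0\}$ we have $\det(d\alpha_4)=c\,\beta$ with $c\ne0$.
\end{lemma}

\begin{proof}
By (a), the forms of weight $14$ modulo $\alpha_4$ are the multiples of
$\beta$. By (c), it suffices to find one point of $\{\alpha_4=0\}$ where
$\det(d\alpha_4)\neq0$.

The form $\alpha_4$ is the theta series of the lattice $E_8$. Expand it
in the off-diagonal entries $z_1,z_2,z_3$ of the period matrix, where
$z_1=\tau_{23}$ and so on. On each shell of $E_8$ the average of $vv^{T}$
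is $|v|^2/8$ times the identity. Hence
\[
\alpha_4=\Big(1+\frac14\sum z_i^2\partial_j\partial_k
+\frac18z_1z_2z_3\,\partial_1\partial_2\partial_3\Big)
\prod_iE_4(\tau_{ii})+O(|z|^4).
\]
Here $\partial_i=\partial/\partial\tau_{ii}$, and the sum has three terms,
with $\{i,j,k\}=\{1,2,3\}$. Put $\tau_{ii}=\rho+t_i$, where
$\rho=e^{2\pi i/3}$ is a simple zero of $E_4$. The leading term of
$\alpha_4$ is then a non-zero multiple of
\[
t_1t_2t_3+\frac14\sum t_iz_i^2+\frac18z_1z_2z_3 .
\]
This cubic vanishes at $z_i=2$, $t_i=t$ if $t^3+3t+1=0$. The determinant
of its gradient matrix there is
\[
\big(t^2+t+\tfrac32\big)\big(t^2-\tfrac t2+\tfrac34\big)^2,
\]
which is non-zero because $t^3+3t+1$ is irreducible over $\Q$. Rescaling
and the implicit function theorem now give a zero of $\alpha_4$ with
$\det(d\alpha_4)\ne0$.
\end{proof}

Let $C_9$ be the curve $y^3=x^4+x$. It is the only curve of genus three
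with an automorphism of order nine, and its automorphism group is cyclic
of order nine \cite{MSSV}. The automorphism $(x,y)\mapsto(\xi^3x,\xi y)$,
where $\xi^9=1$, acts on the forms $dx/y^2$, $dx/y$, $x\,dx/y^2$ by
$\xi,\xi^2,\xi^4$.

\begin{lemma}\label{L:six}
The form $\alpha_6$ vanishes at the Jacobian of $C_9$, and $d\alpha_6$
does not.
\end{lemma}

\begin{proof}
Consider the curves $y^3=x^4+g_2x^2+g_3x+g_4$, and give $g_i$ weight $i$.
The discriminant $\Delta$ of the right-hand side has weight $12$. The
wedge product $\zeta$ of the three forms above has weight $-8/3$. So
$\alpha_6=\varphi\,\zeta^6$, where $\varphi$ is holomorphic on
$\{\Delta\ne0\}$ and has weight $16$.

Suppose the right-hand side acquires exactly one double root. The local
equation is $y^3=w^2+t$, where $t$ is a unit times $\Delta$. The stable
limit is the normalization $C'$, of genus two, with an elliptic tail of
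period $\rho$. The forms $t^{1/6}dx/y^2$, $dx/y$ and $(x-x_0)\,dx/y^2$,
where $x_0$ is the mean of the colliding roots, specialize to a basis of
its holomorphic forms.

The restriction of $\alpha_6$ to products is $E_6\otimes\psi_6$, where
$\psi_6$ is the Eisenstein series of degree two. Therefore
$\varphi/\Delta$ extends across such a point, and its value there is a
non-zero multiple of $E_6(\rho)\psi_6(C')$. By Hartogs' theorem it
extends to $\C^3$. It has weight four, so
\[
\varphi/\Delta=a\,g_4+a'g_2^2 .
\]
It remains to prove that $a\ne0$.

Take $x^4-4x+3=(x-1)^2(x^2+2x+3)$, for which $g_2=0$. With $T=y/(x-1)$,
the curve $C'$ is $Y^2=T^6-8T^3-8$. In terms of the Igusa--Clebsch
invariants, $\psi_6$ is a non-zero multiple of $I_2I_4-3I_6$ \cite{Ig}.
The sextic $T^6+cT^3+d$ has
\[
I_2=6(c^2-40d),\quad I_4=324d(c^2+5d),\quad
I_6=162d(c^4-62c^2d-740d^2).
\]
Thus $I_2I_4-3I_6=1458\,d\,(c^4-26c^2d-20d^2)$, which is non-zero for
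$c=d=-8$. Since $E_6(\rho)\ne0$, we get $a\ne0$.
\end{proof}

\subsection{Reduction to one exceptional value}

\begin{prop}\label{P:63}
Suppose $\la(\Gamma)<1/42$. Then $\la(\Gamma)=1/63$. The form $\beta$ has
a single zero $R$ on $\Gamma$, of order $2/9$. We have $C_R=C_9$, with
exponents $(1,5,7)$ and $e_R=4/9$. Moreover, one of the following holds:
\begin{enumerate}
\item[(i)] $\chi$ has two zeros, each of order $1/14$ and with $e=11/14$;
\item[(ii)] $\chi$ has a single zero $P$, of order $1/7$ and with
$e_P=4/7$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{L:generic}, $\chi$ is not identically zero on $\Gamma$. Its
orders add up to $9\la(\Gamma)<3/14<1/4$. By $(*)$ and
Lemma~\ref{L:hypexp}, each zero has order $1/14$ and $e=11/14$, or order
$1/7$ and $e=4/7$. Hence $\la(\Gamma)$ is $1/126$ or $1/63$.

At a zero of $\chi$, every modular form of weight prime to seven vanishes.
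By (b), $\beta$ does not vanish there. So $\beta$ is not identically zero
on $\Gamma$, and its orders add up to $1/9$ or $2/9$. Let $R$ be one of
its zeros. Then $\chi(R)\ne0$, so $9e_R=0$. By $(*)$, $e_R$ has order
exactly nine, and therefore $C_R=C_9$ and $n=9$.

The exponents at $R$ are $j\cdot(1,2,4)$ modulo $9$ for some $j$ prime to
$3$. Those of $S^2\E\otimes\la^{14}$ are $j(m+98)$ with
$m\in\{2,3,4,5,6,8\}$, and none is divisible by $9$. So $d\beta$ vanishes
at the Jacobian of $C_9$, and $\beta$ has order at least two in $u$. It
follows that $\la(\Gamma)=1/63$ and that $R$ is the only zero of $\beta$.
Finally, $98j\equiv2\pmod 9$ gives $j\equiv7$.
\end{proof}

\subsection{Excluding the exceptional value}

\begin{proof}[Proof of Theorem~\ref{T:main1}, part (1)]
Suppose that $\Gamma$ is as in Proposition~\ref{P:63}. We shall split
$\E$ away from one point, and use the splitting to build four functions on
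$\Gamma$ out of the coefficients of $\Phi$. Their values at $R$ and $P$
will be incompatible.

\smallskip
\emph{Step 1: a pencil of conics.} A non-zero section of $\la^4$, $\la^6$
or $\la^{20}$ would have order at least $7/9$, $6/9$ or $8/9$ at $R$. By
$(*)$ there is no such section. In particular $\alpha_4$ and $\alpha_6$
vanish on $\Gamma$. Put $V=\E\otimes\la^2$. Over $\Gamma$ we then have
sections
\[
q:=d\alpha_4\ \text{ of }S^2V,\qquad
p:=d\alpha_6\ \text{ of }S^2V\otimes\la^2,\qquad
\Phi\ \text{ of }S^4V .
\]
Write
\[
\det(\theta q-p)=d_{14}\theta^3+d_{16}\theta^2+d_{18}\theta+d_{20},
\]
where $d_k$ is a section of $\la^k$. Then $d_{20}=0$. By
Lemma~\ref{L:four}, $d_{14}$ is a non-zero multiple of $\beta$, so $q$ is
non-degenerate away from $R$.

At $R$ the bundle $V$ has a basis $X,Y,Z$ with exponents $6,4,0$, and
$\la^2$ has exponent $8$. The matrix entries of $q$ and $p$ therefore have
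at least the following orders in $u$:
\[
\begin{array}{c|cccccc}
 &ZZ&XY&XX&YY&XZ&YZ\\\hline
q&0&1&3&8&6&4\\
p&8&0&2&7&5&3
\end{array}
\]
Consequently
\[
\det(\theta q-p)\equiv-\theta\,q_{ZZ}\,(\theta q_{XY}-p_{XY})^2
\pmod{u^8}.
\]
Since $d_{14}$ has order two in $u$, the entry $q_{ZZ}$ is a unit and
$q_{XY}$ has order one. By Lemma~\ref{L:six}, $p_{XY}$ is a unit. Hence
neither $d_{16}$ nor $d_{18}$ is identically zero.

In case (i), $d_{16}$ would have order at least $4/7>16/63$ at a zero of
$\chi$, contrary to $(*)$. So we are in case (ii). Now $d_{18}$ has order
at least $2/7=18/63$ at $P$. Thus its order there is exactly $2/7$, and it
has no other zero.

\smallskip
\emph{Step 2: four functions.} Away from $P$ we have $d_{20}=0$ and
$d_{18}\ne0$. So $p$ has rank two, and its kernel in $V^*$ is not
isotropic for $q$. Let $L\subset V$ be the image of this kernel under $q$,
and let $V'\subset V$ be its annihilator. Over $\Gamma\setminus\{P\}$,
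\[
V=L\oplus V',\qquad q=q_L+q',
\]
where $q_L$ is a nowhere vanishing section of $L^2$ and $q'$ is a section
of $S^2V'$.

Away from $P$ and $R$, call a local basis $X,Y,Z$ of $V$ \emph{adapted} if
$Z\in L$, $X,Y\in V'$ and $q=Z^2-4XY$. Such a basis is unique up to
changing the sign of $Z$, exchanging $X$ and $Y$, and replacing $(X,Y)$ by
$(cX,c^{-1}Y)$. Write $\Phi=\sum\Phi_{ij}X^iY^jZ^{4-i-j}$ in an adapted
basis. The products
\[
N_{ij}:=\Phi_{ij}\Phi_{ji},\qquad (i,j)=(1,0),\ (2,1),\ (2,0),\ (4,0),
\]
do not depend on the basis. They are holomorphic functions on
$\Gamma\setminus\{P,R\}$.

\smallskip
\emph{Step 3: the limit at $R$.} By Step 1, $q'/u$ is holomorphic and
non-degenerate near $R$. Factoring it, we obtain a holomorphic basis
$X,Y,Z$ with exponents $6,4,0$ such that $Z\in L$, $X,Y\in V'$ and
$q=Z^2-4uXY$. In this basis the coefficient of $X^iY^jZ^{4-i-j}$ in $\Phi$
has order in $u$ at least the residue of $6i+4j$ modulo $9$. For the four
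pairs $(i,j)$, the orders of the coefficients with indices $(i,j)$ and
$(j,i)$ add up to at least
\[
6+4,\qquad 7+5,\qquad 3+8,\qquad 6+7 .
\]
Passing to the adapted basis $uX,Y,Z$ lowers these sums by $i+j=1,3,2,4$
respectively. Hence all four functions $N_{ij}$ extend over $R$ and vanish
there.

\smallskip
\emph{Step 4: the limit at $P$.} By Lemma~\ref{L:hypexp}, $C_P$ is the
curve $y^2=x^7+1$. Its automorphism group is cyclic of order $14$, and the
hyperelliptic involution acts on $\la$ by $-1$. As $e_P=4/7$, we have
$n=7$, and the forms $dx/y$, $x\,dx/y$, $x^2dx/y$ have exponents $3,6,2$.
The corresponding basis $A,D,A'$ of $V$ has exponents $4,0,3$, and $\la^2$
has exponent $1$. The orders in $u$ are at least:
\[
\begin{array}{c|cccccc}
 &DD&AA'&AA&A'A'&AD&A'D\\\hline
q&0&0&1&6&4&3\\
p&1&1&2&0&5&4
\end{array}
\]
Pass to the rescaled basis
\[
\hat A=u^{1/2}A,\qquad D,\qquad \hat A'=u^{-1/2}A' .
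\]
In this basis $q$ and $p/u$ have limits $\hat q$ and $\hat p$ as $u\to0$.
Both limits are even in $D$, and
\[
\hat q=c_0D^2+\hat A\,(c_1\hat A'+c_2\hat A),\qquad c_0c_1\ne0 .
\]
Since $d_{18}/u^2$ is a unit, $\hat p$ has rank two and its kernel is not
isotropic for $\hat q$. So $L$ and $V'$ converge in the rescaled basis.
The limit $\hat L$ is invariant under $D\mapsto-D$. It is therefore
spanned by $D$ or contained in $\langle\hat A,\hat A'\rangle$.

Suppose first that $\hat L=\langle D\rangle$. Then $L$ is spanned near $P$
by $D+hA+h'A'$, where $h$ and $h'$ are meromorphic in $u$ and are
$o(|u|^{-1/2})$. So they are holomorphic, and by equivariance they vanish
at $u=0$. The splitting of Step 2 then extends over $P$, with $q_L$
nowhere zero. Thus $\deg L=0$, and $\E$ has the direct summand
$L\otimes\la^{-2}$ of negative degree. This contradicts Fujita's theorem
\cite{Fu} that quotients of the Hodge bundle over a complete curve have
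non-negative degree.

Hence $\hat L\subset\langle\hat A,\hat A'\rangle$. After scaling $D$, we
can choose a basis $Z,T$ of this plane with
\[
Z\in\hat L,\qquad \hat q=Z^2-T^2+D^2,\qquad \hat A\in\C\,(Z-T).
\]
Define $X$ and $Y$ by $T=X+Y$ and $D=X-Y$. Then $X,Y,Z$ is a limit of
adapted bases.

We now compute the limit of $\Phi$. Since $\chi$ has order one in $u$,
\S\ref{S:facts} gives $\Phi=Q^2+u^2K$, where we have absorbed units into
$Q$ and $K$. Write $Q=Q_0+uQ_1+\cdots$ and $K=K_0+\cdots$ in the basis
$A,D,A'$. The smooth conic $Q_0$ is a combination of $D^2$ and $AA'$. The
coefficient $2Q_0Q_1$ of $u$ has exponent one, so $Q_1=aA^2$ for a
constant $a$. The coefficient of $u^2$ has exponent two, so it is a
combination of $A^4$ and $A'^3D$. Therefore
\[
K_0\equiv kA^4+k'A'^3D\pmod{Q_0}.
\]
Here $k\ne0$, because $K_0$ meets $Q_0$ in eight distinct points.

The monomial $A^iD^{4-i-j}A'^j$ has exponent $4(i-j)$ modulo $7$, and the
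rescaling lowers the order of its coefficient by $(i-j)/2$. So $\Phi$
converges in the rescaled basis, and only the monomials with $i-j=0,2,4$
survive. The limit is $(Q_0+a\hat A^2)^2+k\hat A^4$. Up to a non-zero
factor it has the form
\[
\hat\Phi=\mathcal Q^2+\mu\,(Z-T)^2\mathcal Q+\nu\,(Z-T)^4,\qquad
\mathcal Q=Z^2-T^2+\kappa D^2,
\]
and $k\ne0$ means that $\mu^2\ne4\nu$.

\smallskip
\emph{Step 5: the contradiction.} By Step 4 the functions $N_{ij}$ are
bounded near $P$. So they are holomorphic on the compact curve $\Gamma$,
and by Step 3 they vanish identically. The quartic $\hat\Phi$ is symmetric
in $X$ and $Y$. Hence its coefficients of $XZ^3$, $X^2YZ$, $X^2Z^2$ and
$X^4$ all vanish:
\begin{align*}
-2\mu-4\nu&=0, & 6\mu-12\nu+2\mu\kappa&=0,\\
2(\kappa-1)+\mu\kappa+6\nu&=0, & (\kappa-1)^2+\mu(\kappa-1)+\nu&=0 .
\end{align*}
The first equation gives $\mu=-2\nu$, and then $\nu\ne0$ because
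$\mu^2\ne4\nu$. The second gives $\kappa=-6$. The last two become
$18\nu=14$ and $15\nu=-49$, which is impossible.
\end{proof}

\subsection{Automorphisms}

\begin{proof}[Proof of Theorem~\ref{T:main1}, part (3)]
By Lemma~\ref{L:generic}, $G=\Aut(f)$ acts faithfully on $B$. The moduli
map factors through $\Gamma=B/G$, so part (1) gives
\[
\sigma(S)=4\,|G|\,\la(\Gamma)\ge\frac{4\,|G|}{42}.
\]

The hyperbolic triangle group of type $(2,14,6)$ has torsion-free normal
subgroups of arbitrarily large finite index $d$. Each defines a Galois
cover $B\to\P^1$ with ramification indices $2,14,6$ over $0,1,\infty$. The
Galois group acts on the pull-back of \eqref{E:family}. This action
extends to $S$, by the uniqueness of smooth models. By \eqref{E:sign} the
group has order $d=21\sigma(S)/2$.
\end{proof}

\section{Relation to other work}\label{S:other}

\subsection{Small signature}
Smooth surface bundles of signature four exist in every fibre genus at
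least three \cite{EKKOS}. They are built from relations in mapping class
groups, a method that gives no complex structure. Kodaira fibrations of
signature $16$ were constructed in \cite{BDS} and \cite{LLR} as branched
covers of products of curves. Theorem~\ref{T:main2} answers the question
in \cite{LLR} about signatures $4$, $8$ and $12$, and does so in fibre
genus three.

\subsection{Complete curves in $M_3$}
Explicit complete curves in $M_3$ were given by Zaal \cite{Za}. Grushevsky
and Ritzenthaler \cite{GR} recently constructed one of geometric genus
five. The curve defined by \eqref{E:family} is rational and is defined
over $\Q$.

\subsection{Modular invariants}
Liu and Tan \cite{LT} studied lower bounds for the modular invariants of
fibrations with a singular stable fibre. Sharp bounds in genus three are
the subject of the recent preprint \cite{Sh}. The number $1/42$ also
occurs there, as the extremal Hodge degree of a hyperelliptic fibration.
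Such a fibration necessarily has a singular stable fibre, so it lies
outside the class treated in Theorem~\ref{T:main1}.

\begin{remark}
We have not shown that \eqref{E:family} is the only curve of Hodge degree
$1/42$, nor that the range of base genera in Theorem~\ref{T:main2} is
optimal. The inequality $c_1^2<3c_2$ for Kodaira fibrations \cite{Liu}
gives only the necessary condition $2b-2>3n$. For signature four, the base
genera $3\le b\le6$ are not decided here.
\end{remark}

\end{document}
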